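\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\oK}{\overline{K}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ML}{ML}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
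\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Out}{Out}

\title[Primitivity of pseudo-Anosov automorphisms]{The primitivity of pseudo-Anosov automorphisms of character varieties and an application}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a mapping class of a closed surface of genus $\ge 2$ acts primitively on the $\SL_2(\C)$-character variety if and only if it is pseudo-Anosov. A pseudo-Anosov class preserves no algebraic foliation or web either, and the only subbundles of tensor bundles that it preserves are those determined by the symplectic form. As an application, we classify these automorphisms up to birational conjugacy.
\end{abstract}

\maketitle

\section{Introduction}

Varieties are defined over $\C$ unless we say otherwise. Let $\Sigma$ be a closed oriented surface of genus $g\ge 2$, with fundamental group $\pi$. The mapping class group $\Mod(\Sigma)$ acts on the character variety
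$$X:=\Hom(\pi,\SL_2(\C))/\!/\SL_2(\C),$$
an affine variety of dimension $n:=6g-6$, and preserves Goldman's symplectic form $\omega$. We study the integrability problem for a single mapping class: can its dynamics on $X$ be reduced to lower dimension by algebraic means? Theorem \ref{thm1} answers this for every mapping class in every genus, and Theorem \ref{thm2} is an application of the method.

The basic notion is due to Zhang \cite{Zh09}.

\begin{definition}\label{def1}
A birational automorphism $f$ of a variety $Y$ is {\it imprimitive} if there are a dominant rational map $p:Y\dashrightarrow Z$ with connected fibers and $f_Z\in\Bir(Z)$ such that $0<\dim Z<\dim Y$ and $p\circ f=f_Z\circ p$. Otherwise $f$ is {\it primitive}.
\end{definition}

Much is known about large groups of mapping classes. The whole group is ergodic on the ${\rm SU}(2)$-characters (\cite{Go97}, \cite{GX11}), and monodromy groups of Lefschetz pencils are studied in \cite{KPS03} and \cite{Ba26}. For the four-punctured sphere, the relative character varieties are cubic surfaces. There Cantat and Loray \cite{CL09} proved that the mapping class group preserves no curve, foliation or web, and Cantat \cite{Ca09} described the dynamics of individual pseudo-Anosov classes.

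For one pseudo-Anosov class of a closed surface, Goldman raised the question of ergodicity \cite[Problem 2.8]{Go06}. This has led to a search for invariant algebraic structures (\cite{Sa24}, \cite{Sa25}; see Remark \ref{rem2}). March\'e observed that there is no non-constant invariant {\it regular} function (see \cite{Sa24}). This does not exclude a fibration whose base is moved, nor a foliation. Indeed, on the Cayley cubic every pseudo-Anosov class is a quotient of a monomial map and preserves two foliations.

Put $R:=\C[X]$ and $K:=\C(X)$, and fix an algebraic closure $\oK$. The generic tangent space $T_K:={\rm Der}_{\C}(K)$ and its extension $T:=T_K\otimes_K\oK$ are symplectic vector spaces. By a {\it web} we mean a non-empty finite Galois-stable set of subspaces $0\ne W\subsetneq T$. No integrability is assumed. Thus a non-trivial foliation or distribution, with arbitrary singularities, on $X$ or on a generically finite cover of $X$, defines a web.

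\begin{theorem}\label{thm1}
A mapping class $\varphi\in\Mod(\Sigma)$ acts primitively on $X$ if and only if it is pseudo-Anosov. Moreover, if $\varphi$ is pseudo-Anosov, then:
\begin{enumerate}
\item For every $r\ge1$ and every $\varphi$-invariant $K$-subspace $W\subset T_K^{\otimes r}$, the space $W\otimes_K\oK$ is stable under the symplectic group $\Symp(T)$.
\item $\varphi$ preserves no web.
\end{enumerate}
\end{theorem}

Nothing is assumed about the stretch factor or the invariant laminations of $\varphi$. The theorem concerns algebraic structures and makes no assertion about ergodicity. It also shows that there is no analogue of the Cayley cubic for closed surfaces:

\begin{corollary}\label{cor1}
Let $\varphi$ be pseudo-Anosov. Let $q:Y\dashrightarrow X$ be dominant and generically finite, and let $f\in\Bir(Y)$ satisfy $q\circ f=\varphi\circ q$. Then $f$ is primitive, and $f$ is not a group automorphism of an algebraic torus or of an abelian variety.
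\end{corollary}

Theorem \ref{thm1} and Corollary \ref{cor1} are proved in Section 2. We attach to an eigentensor of $\varphi$ a piecewise linear function on the space of measured laminations. This function vanishes at the attracting lamination of $\varphi$. Being rational, it then vanishes at a multicurve, which brings Dehn twists into play. We rely on the valuations of March\'e and Simon (\cite{MS21}, \cite{MS24}) and on the Fourier expansions of Charles and March\'e \cite{CM12}. The passage between Dehn twists and Hamiltonian flows of traces goes back to \cite{Go97} and \cite{GX11}.

Let $M$ denote $\Out(\pi)$ if $g\ge3$, and the quotient of $\Out(\pi)$ by the hyperelliptic involution if $g=2$.

\begin{theorem}\label{thm2}
Two pseudo-Anosov classes are conjugate in $\Bir(X)$ if and only if they are conjugate in $M$. The centralizer in $\Bir(X)$ of a pseudo-Anosov class is virtually cyclic.
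\end{theorem}

Theorem \ref{thm2} is proved in Section 3. We now fix the terminology and state the known results that we use.

\begin{remark}\label{rem1}
A {\it curve} is an isotopy class of essential simple closed curves on $\Sigma$. A {\it multicurve} $\Gamma$ is a finite disjoint union of curves, possibly empty and possibly with parallel components. We write $t_\Gamma\in R$ for the product of the trace functions of its components. A mapping class $\psi$ acts on $R$ by $\psi t_\Gamma=t_{\psi\Gamma}$.

\begin{enumerate}
\item The variety $X$ is irreducible and normal (\cite{BS23}). The open set $X^0$ of irreducible characters is smooth and symplectic, and the variety $U$ of irreducible representations is a principal $\PGL_2$-bundle over it (\cite{Go84}). The complement $X\setminus X^0$ has codimension $4g-6\ge2$.

\item The space $\ML$ of measured laminations is a finite union of $n$-dimensional rational polyhedral cones, whose rational points are weighted multicurves. Each intersection function $i(\cdot,\Gamma)$ is continuous, and is linear with rational coefficients on the cones of a finite rational subdivision. There is a finite set $\sG$ of curves such that $\lambda\mapsto(i(\lambda,\gamma))_{\gamma\in\sG}$ is injective. If $\varphi$ is pseudo-Anosov, then $\varphi\lambda_+=\theta\lambda_+$ for some $\lambda_+\ne0$ and $\theta>1$. Moreover $i(\varphi^k\Gamma,\Gamma')\to\infty$ for all non-empty multicurves $\Gamma$, $\Gamma'$. See \cite{FLP79}, \cite{PH92}.

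\item The $t_\Gamma$ form a basis of $R$ (\cite{PS00}, \cite{CM12}). For $\lambda\in\ML$ set
$$v_\lambda\Big(\sum c_\Gamma t_\Gamma\Big):=\max\{i(\lambda,\Gamma)\mid c_\Gamma\ne0\},\qquad v_\lambda(0):=-\infty .$$
Then $v_\lambda(fh)=v_\lambda(f)+v_\lambda(h)$ (\cite[Proposition 1.2]{MS21}), so $-v_\lambda$ extends to a valuation of $K$. By \cite{MS24}, the Poisson bracket on $R$ satisfies
\begin{equation}\label{eqP}
v_\lambda(\{f,h\})\le v_\lambda(f)+v_\lambda(h).
\end{equation}

\item For a curve $a$, choose $x_a\in\oK$ with $x_a+x_a^{-1}=t_a$. The twist flow $\Phi_a^s$ cuts a local system along $a$ and reglues it by ${\rm diag}(e^s,e^{-s})$, in an eigenbasis of the holonomy of $a$. By \cite{Go86}, it is generated by the derivation
$$\partial_a:=\frac{c}{x_a-x_a^{-1}}\{t_a,\cdot\}\in T,$$
where $c\in\C^\times$ depends only on the normalization of $\omega$. Regluing by the holonomy itself, that is, taking $e^s=x_a$, gives a Dehn twist $\tau_a$ along $a$.

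\item Let $a_1,\dots,a_m$ be a pants decomposition, where $m=3g-3$. Put
$$B:=R\big[x_{a_j}^{\pm1},\,(x_{a_j}-x_{a_j}^{-1})^{-1}\ ;\ 1\le j\le m\big]\subset\oK .$$
The $\partial_{a_j}$ commute and define a grading $B=\bigoplus_{k\in\Z^m}B_k$, with $\partial_{a_j}=k_j$ on $B_k$ and $x_{a_j}\in B_0$. By (4), $\tau_{a_j}$ extends to $B$ as multiplication by $x_{a_j}^{k_j}$ on $B_k$.

For a multicurve $\Gamma$, put $k(\Gamma):=(i(a_j,\Gamma))_j$. The component of $t_\Gamma$ of degree $k$ vanishes unless $|k_j|\le k(\Gamma)_j$ for all $j$. Let $z_\Gamma$ be the component of degree $k(\Gamma)$. Then the $z_\Gamma$ with a given value of $k(\Gamma)$ are linearly independent over $\C$. See \cite[Section 4 and the proof of Theorem 5.3]{CM12}, where the computation is made on the Zariski dense set of ${\rm SU}(2)$-characters.
\end{enumerate}
\end{remark}

\section{Proof of Theorem \ref{thm1}.}

We begin with the divisors on $X$. They will allow us to replace an invariant subbundle by a regular eigentensor.

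\begin{lemma}\label{lem21}
We have $R^\times=\C^\times$, and the divisor class group ${\rm Cl}(X)=\Pic(X^0)$ is torsion.
\end{lemma}

\begin{proof}
Each $v_\lambda$ is non-negative on $R\setminus\{0\}$. So a unit $f$ satisfies $v_\lambda(f)=0$ for all $\lambda$, and is constant.

As $\PGL_2$ is connected and has no non-trivial character, it has only constant units. Hence a nowhere vanishing section of the pullback to $U$ of a line bundle on $X^0$ descends to $X^0$. It follows that $U$ has only constant units and that $\Pic(X^0)\to\Pic(U)$ is injective. It remains to show that $\Pic(U)$ is torsion.

Put $d:=\dim U=6g-3$. The absolutely irreducible representations give a model of $U$ over $\Z$. We first show that, for odd $q$,
\begin{equation}\label{eqcount}
\#U(\F_q)=q^d+O(q^{d-2}).
\end{equation}
The non-trivial irreducible characters of $\SL_2(\F_q)$ consist of $q-1$ characters of degree $q$ or $q\pm1$, and four of degree $(q\pm1)/2$. Note that $4g-1\le d-2$. So the Frobenius formula gives
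$$\#\Hom(\pi,\SL_2(\F_q))=(q^3-q)^{2g-1}\sum_\chi\chi(1)^{2-2g}=q^d+q^{4g}+O(q^{d-2}).$$

A representation preserving a given line in $\F_q^2$ is given by a homomorphism $\eta:\pi\to\F_q^\times$ and a cocycle in $Z^1(\pi,\eta^2)$. This space has dimension $2g-1$, except for the $2^{2g}$ homomorphisms with $\eta^2=1$, where it has dimension $2g$. So there are $q^{4g}+O(q^{4g-1})$ pairs of a representation and an invariant line.

Consider a representation that is reducible over $\overline{\F}_q$. Either it has exactly one invariant line, which is then defined over $\F_q$, or its image lies in a maximal torus defined over $\F_q$. The latter kind accounts for $O(q^{2g+2})$ representations and pairs, and $2g+2\le4g-1$. So there are $q^{4g}+O(q^{d-2})$ representations that are reducible over $\overline{\F}_q$. This proves (\ref{eqcount}).

Let $\overline U$ be a smooth projective compactification of $U$ over a number field, whose boundary is a simple normal crossing divisor with geometrically irreducible components $Z_1,\dots,Z_e$. Reduce modulo a prime of good reduction and odd characteristic, and let $\F_q$ run through the finite extensions of the residue field. By the Weil conjectures \cite{De74},
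$$\#U(\F_q)=q^d-{\rm tr}({\rm Fr}_q|H^{2d-1})+{\rm tr}({\rm Fr}_q|H^{2d-2})-eq^{d-1}+O(q^{d-3/2}).$$
Here $H^j$ is the $\ell$-adic cohomology of $\overline U$, on which the eigenvalues have modulus $q^{j/2}$. There are arbitrarily large $q$ for which the arguments of all these eigenvalues are arbitrarily close to $0$. Comparing with (\ref{eqcount}) and using Poincar\'e duality, we get first $b_1(\overline U)=0$ and then $b_2(\overline U)=e$.

Therefore $\Pic(\overline U_{\C})\otimes\Q$ has dimension at most $e$. The classes of the $Z_j$ are linearly independent in it, since $U$ has only constant units. So they span it, and $\Pic(U)$ is torsion.
\end{proof}

\begin{lemma}\label{lem22}
Let $H\subset\Mod(\Sigma)$ be a subgroup under which every non-empty multicurve has an infinite orbit. Then $H$ preserves no non-zero effective Weil divisor on $X$, and $K^H=\C$.
\end{lemma}

\begin{proof}
Let $Z$ be an invariant effective divisor. By Lemma \ref{lem21} and normality, a positive multiple of $Z$ is the divisor of some $h\in R$, and $\psi h\in\C^\times h$ for all $\psi\in H$. So $H$ permutes the finitely many multicurves that occur in $h$. Hence $h$ is constant and $Z=0$. Applying this to the zeros and to the poles of a non-zero $f\in K^H$, we find that $f\in R^\times=\C^\times$.
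\end{proof}

\begin{remark}\label{rem2}
Lemma \ref{lem22} applies to the group generated by a pseudo-Anosov class. It is compatible with the invariant functions of \cite{Sa24}, which live on a representation variety or concern a non-orientable surface. It is not compatible with the statement announced in \cite[Theorem 1.2]{Sa25}, that some pseudo-Anosov classes in genus two have a non-constant invariant rational function on the ${\rm SU}(2)$-character variety. For this reason we kept the term $q^{4g}$ in the count above. It matters only when $g=2$, and it cancels in that case too.
\end{remark}

We regard $D\in T^{\otimes r}$ as a map $D(f_1,\dots,f_r)=D(df_1,\dots,df_r)$ on $\oK^r$ which is a derivation in each variable. We call $D$ a {\it regular tensor} if it maps $R^r$ to $R$. By normality, every section of the $r$-th tensor power of the tangent bundle of $X^0$ is a regular tensor. Mapping classes act on regular tensors by
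$$(\psi D)(f_1,\dots,f_r)=\psi\big(D(\psi^{-1}f_1,\dots,\psi^{-1}f_r)\big).$$
For a regular tensor $D\ne0$ and $\lambda\in\ML$, define
$$u_D(\lambda):=\sup\Big\{v_\lambda(D(f_1,\dots,f_r))-\sum_{l=1}^r v_\lambda(f_l)\ \Big|\ f_l\in R\setminus\{0\}\Big\}.$$
We also put $u_0:=-\infty$. Clearly $u_{\psi D}(\psi\lambda)=u_D(\lambda)$.

\begin{lemma}\label{lem23}
The functions $t_\gamma$, $\gamma\in\sG$, contain a transcendence basis of $K$, and the supremum defining $u_D(\lambda)$ is attained with all $f_l$ among them. In particular, for $D\ne0$, the function $u_D$ is finite and continuous, and is linear with rational coefficients on the cones of a finite rational subdivision of $\ML$.
\end{lemma}

\begin{proof}
Suppose first that $\lambda$ has $\Q$-linearly independent coordinates in one of the cones of $\ML$. Such $\lambda$ are dense. Near $\lambda$, the map $(i(\cdot,\gamma))_{\gamma\in\sG}$ is rational, linear and injective. So we can choose $y_1,\dots,y_n$ among the $t_\gamma$ such that the $v_\lambda(y_j)$ are linearly independent over $\Q$. Then $y_1,\dots,y_n$ is a transcendence basis, and $v_\lambda$ is monomial on $\C(y_1,\dots,y_n)$.

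Put $\delta_j:=y_j\,\partial/\partial y_j\in T_K$. The field of Hahn series in the monomials $y^k$, $k\in\Q^n$, ordered by $-v_\lambda$, is algebraically closed. The extensions of a valuation to an algebraic closure are all conjugate. So $K$ embeds in this Hahn field over $\C(y_1,\dots,y_n)$, compatibly with $v_\lambda$. The derivation $\delta_j$ acts term by term on Hahn series, because derivations extend uniquely to algebraic extensions. Hence $v_\lambda(\delta_jf)\le v_\lambda(f)$ for all $f\in K$.

Let $u'(\lambda)$ be the maximum taken only over $f_l\in\{t_\gamma\mid\gamma\in\sG\}$. It is finite for every $\lambda$, as $D$ does not vanish on a transcendence basis. For $\lambda$ as above, substituting $df_l=\sum_j\delta_j(f_l)\,dy_j/y_j$ in $D$ gives
$$v_\lambda(D(f_1,\dots,f_r))\le u'(\lambda)+\sum_l v_\lambda(f_l).$$
For fixed $f_1,\dots,f_r$, both sides are continuous in $\lambda$. So the inequality holds on all of $\ML$, and $u_D=u'$. The last assertion now follows from Remark \ref{rem1} (2) and (3).
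\end{proof}

Next we compute $u_D$ on weighted multicurves. Take a pants decomposition $a_1,\dots,a_m$ and the graded ring $B$ of Remark \ref{rem1} (5). Since
\begin{equation}\label{eqdx}
\frac{dx_a}{x_a}=\frac{dt_a}{x_a-x_a^{-1}},
\end{equation}
a regular tensor $D\ne0$ maps $B^r$ to $B$. As $B$ is generated by finitely many homogeneous elements, we can write $D=\sum_{s\in S}D_s$. Here $S\subset\Z^m$ is finite and $D_s\ne0$ is a multiderivation of $B$ that raises the total degree by $s$.

\begin{lemma}\label{lem24}
For all $w_1,\dots,w_m\ge0$,
$$u_D\Big(\sum_j w_ja_j\Big)=\max_{s\in S}\sum_j w_j|s_j| .$$
\end{lemma}

\begin{proof}
We first show that $S$ is stable under changing the sign of any coordinate. Suppose that $\prod_{j\in J}(t_{a_j}^2-4)=h^2$ with $J\ne\emptyset$ and $h\in K$. Then $h\in R$ by normality, and $v_{a_j}(h)=0$ for all $j$. So $h$ is a polynomial in $t_{a_1},\dots,t_{a_m}$. This is impossible, since these functions are algebraically independent by Remark \ref{rem1} (3).

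Hence, for each $j$, there is an automorphism of $K(x_{a_1},\dots,x_{a_m})$ over $K$ that inverts $x_{a_j}$ and fixes the other $x_{a_l}$. It preserves $B$ and $D$, changes the sign of $\partial_{a_j}$, and fixes the other $\partial_{a_l}$. This gives the symmetry of $S$.

Put $\lambda:=\sum w_ja_j$. It now suffices to prove $u_D(\lambda)=\max_{s\in S}w\cdot s$. By continuity, we may assume that the $w_j$ are positive and linearly independent over $\Q$. For $0\ne f\in B$, let ${\rm top}(f)$ be the non-zero component of $f$ whose degree $k$ maximizes $w\cdot k$. If $f\in R$, then Remark \ref{rem1} (5) shows that this maximum is $v_\lambda(f)$ and that ${\rm top}(f)$ is a linear combination of the $z_\Gamma$. In particular $u_D(\lambda)\le\max_{s\in S}w\cdot s$.

Every homogeneous $z\in B\setminus\{0\}$ satisfies a non-trivial equation $\sum f_jz^j=0$ with $f_j\in R$. The terms of top degree give a non-trivial equation for $z$ whose coefficients are some of the ${\rm top}(f_j)$. So $B$ is algebraic over the field generated by the $z_\Gamma$.

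Let $s\in S$ maximize $w\cdot s$. By the last paragraph, there are multicurves with $D_s(z_{\Gamma_1},\dots,z_{\Gamma_r})\ne0$. This element is then ${\rm top}(D(t_{\Gamma_1},\dots,t_{\Gamma_r}))$, and therefore $u_D(\lambda)\ge w\cdot s$.
\end{proof}

The next proposition is the main step.

\begin{proposition}\label{prop25}
Let $\varphi$ be pseudo-Anosov, and let $D\ne0$ be a regular tensor with $\varphi D\in\C^\times D$. Then $D\in T^{\otimes r}$ is fixed by $\Symp(T)$.
\end{proposition}

\begin{proof}
Put $u:=u_D$, and let $\sC$ be the set of curves $a$ with $u(a)=0$. The function $u$ is $\varphi$-invariant and homogeneous. Hence $u(\lambda_+)=\theta u(\lambda_+)$, so $u(\lambda_+)=0$. By Lemma \ref{lem23}, the zero set of $u$ is a finite union of rational polyhedral cones. As it contains $\lambda_+\neq 0$, it contains a non-zero weighted multicurve. By Lemma \ref{lem24}, each component of this multicurve belongs to $\sC$.

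Thus $\sC$ is non-empty and $\varphi$-invariant. By Remark \ref{rem1} (2), we obtain:
\begin{equation}\label{eqfill}
\text{any two non-empty multicurves meet a common curve of }\sC .
\end{equation}
Here ``meet'' means that the geometric intersection number is positive.

Let $V$ be the $\C$-vector space of regular tensors $D'$ of order $r$ with $u_{D'}\le u$. An element $D'\in V$ is determined by the functions $D'(t_{\gamma_1},\dots,t_{\gamma_r})$ with $\gamma_l\in\sG$. The multicurves occurring in these functions have bounded intersection numbers with all curves of $\sG$, and there are finitely many such multicurves. Hence $\dim_\C V<\infty$.

For a curve $a$, define a $\oK$-linear endomorphism of $T$ by
$$N_a(\xi):=\frac{\xi(x_a)}{x_a}\,\partial_a .$$
By (\ref{eqdx}), it is a non-zero constant multiple of $\xi\mapsto\omega(\partial_a,\xi)\partial_a$. So $N_a\in\mathfrak{sp}(T)$ and $N_a^2=0$. We let $N_a$ act on $T^{\otimes r}$ through the Lie algebra action.

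\begin{claim}\label{cl26}
Let $a\in\sC$. Then $N_aV\subset V$ and $\tau_a\sC=\sC$.
\end{claim}

\begin{proof}
Let $0\neq D'\in V$, and complete $a$ to a pants decomposition. As $u_{D'}(a)\le0$, Lemma \ref{lem24} shows that $D'$ has degree $0$ for the grading by $\partial_a$. If $f\in B$ satisfies $\partial_af=jf$, then
$$d(\tau_a^{-1}f)=d(x_a^{-j}f)=x_a^{-j}\Big(df-\partial_a(f)\frac{dx_a}{x_a}\Big).$$
Substitute this in the definition of $\tau_aD'$. The powers of $x_a$ cancel, and we get
\begin{equation}\label{eqtw}
\tau_aD'=(1-N_a)^{\otimes r}D'=\exp(-N_a)D' .
\end{equation}
By (\ref{eqdx}), this says that $(\tau_aD')(f_1,\dots,f_r)$ is obtained from $D'(df_1,\dots,df_r)$ by replacing each $df_l$ with
$$df_l-\frac{c\,\{t_a,f_l\}}{t_a^2-4}\,dt_a .$$
We have $v_\lambda(t_a^2-4)=2v_\lambda(t_a)$. So, for $f_l\in R$, the inequality (\ref{eqP}) gives
$$v_\lambda\Big(\frac{\{t_a,f_l\}}{t_a^2-4}\Big)+v_\lambda(t_a)\le v_\lambda(f_l).$$
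Expanding by multilinearity, we obtain $u_{\tau_aD'}\le u_{D'}$. As $\tau_aD'$ is regular, $\tau_aV\subset V$. Equality holds since $\dim V<\infty$.

The operator $N_a$ is nilpotent on $T^{\otimes r}$, so it is a polynomial in $\exp(-N_a)$ with rational coefficients. Hence $N_aV\subset V$ by (\ref{eqtw}). Finally, $\tau_a^{\pm1}D\in V$ means that $u\circ\tau_a^{\mp1}\le u$. So $u$ is $\tau_a$-invariant, and so is $\sC$.
\end{proof}

\begin{claim}\label{cl27}
The vectors $\partial_a$, $a\in\sC$, span $T$.
\end{claim}

\begin{proof}
We first show that the derivations $\{t_a,\cdot\}$, $a\in\sC$, have no common non-constant first integral in $K$. Let $f\in K$ satisfy $\partial_af=0$, and form $B$ for a pants decomposition containing $a$. The ideal $\{h\in B\mid hf\in B\}$ is non-zero and $\partial_a$-stable, so it contains a non-zero eigenvector $h$ of $\partial_a$. Then $h$ and $hf$ lie in the same eigenspace, and hence $\tau_af=f$.

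A common first integral is therefore invariant under $H:=\langle\tau_a\mid a\in\sC\rangle$. A multicurve with a finite $H$-orbit is fixed by a non-zero power of each $\tau_a$, so it is disjoint from every $a\in\sC$. It is empty by (\ref{eqfill}). Lemma \ref{lem22} now shows that a common first integral is constant.

Let $E\subset T_K$ be the span of the $\{t_a,\cdot\}$, $a\in\sC$. We show next that $E$ is a foliation. Let $L\subset\oK$ be the algebraic closure of $\C(t_a\mid a\in\sC)$. For $a,b\in\sC$, write $t_b=\sum_jf_j$ with $\partial_af_j=jf_j$. By Claim \ref{cl26},
$$\sum_jx_a^{jk}f_j=t_{\tau_a^kb}\in L\qquad(k\in\Z).$$
Inverting a Vandermonde matrix, we get $f_j\in L$ for all $j$. So $\partial_at_b\in L$, and $\{t_a,t_b\}\in L$. The differential of $\{t_a,t_b\}$ is thus a linear combination of the differentials of the traces of curves in $\sC$. Hence its Hamiltonian vector field lies in $E$, and $E$ is closed under the Lie bracket.

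Assume that $E\ne T_K$. Choose $p_0\in X^0$ at which $E$ is regular and $t_a\ne\pm2$ for all $a\in\sC$. For a finite sequence $b_1,\dots,b_k$ in $\sC$, consider the germ at $(p_0,0)$ of
$$(p,s_1,\dots,s_k)\longmapsto\big(p,\ \Phi_{b_k}^{s_k}\circ\dots\circ\Phi_{b_1}^{s_1}(p)\big)\in X\times X .$$
Let $Y$ be the Zariski closure of its image. It is irreducible and contains the diagonal. The germ is an algebraic function of $p,e^{s_1},\dots,e^{s_k}$, so $\dim Y$ equals its generic rank. Its second component stays in the local leaf of $E$ through $p$. Hence $\dim Y\le n+\dim_K E<2n$.

Choose the sequence so that $\dim Y$ is maximal. Appending any $a\in\sC$ then does not change $Y$. So the non-zero ideal $I\subset R\otimes_\C R$ of $Y$ is stable under all the operators $1\otimes\{t_a,\cdot\}$, $a\in\sC$. The same is true of its extension $I_K\subset R\otimes_\C K$.

Take a non-zero element $\sum_{j=1}^lf_j\otimes h_j\in I_K$ with $l$ minimal. The $f_j$ are linearly independent over $\C$, and we may assume that $h_1=1$. Applying $1\otimes\{t_a,\cdot\}$ gives a shorter element of $I_K$, which must vanish. So all the $h_j$ are common first integrals, and hence constants. Thus $f\otimes1\in I_K$ for some $f\in R\setminus\{0\}$, that is, $f\otimes h\in I$ for some $h\in R\setminus\{0\}$. Restricting to the diagonal gives $fh=0$, a contradiction.
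\end{proof}

\begin{claim}\label{cl28}
Let $a,b\in\sC$ with $i(a,b)>0$. Then $\omega(\partial_a,\partial_b)\ne0$ and $N_aD=0$.
\end{claim}

\begin{proof}
Put $\beta:=\partial_a(x_b)/x_b=-\partial_b(x_a)/x_a\in\oK$. It is a non-zero constant multiple of $\omega(\partial_a,\partial_b)$, and
\begin{equation}\label{eqbeta}
c^2\{t_a,t_b\}^2=\beta^2(t_a^2-4)(t_b^2-4).
\end{equation}
We show that $\beta\notin\C$. Lift the holonomy of a hyperbolic structure on $\Sigma$ to $\SL_2(\R)$. Its orbit under $\Phi_a^s$, $s\in\R$, is a Fenchel--Nielsen twist line, along which $t_a^2>4$ and $t_b^2>4$. As $i(a,b)>0$, the length of $b$ tends to infinity at both ends of this line. So $t_b$ is non-constant on the line and has a critical point there. Thus $\{t_a,t_b\}$ vanishes at some but not all points of the line. By (\ref{eqbeta}), $\beta$ is not constant, and so it is transcendental over $\C$.

We have $N_a\partial_b=-\beta\partial_a$ and $N_b\partial_a=\beta\partial_b$. Both $N_a$ and $N_b$ vanish on the symplectic complement of the plane $\langle\partial_a,\partial_b\rangle$. Let $A$ be either $N_a-N_b$ or $N_a+N_b$. Then $A$ is diagonalizable on $T$, with eigenvalues $0,\pm\beta$ in the first case and $0,\pm\sqrt{-1}\beta$ in the second. So $A$ is diagonalizable on $T^{\otimes r}$, and all its non-zero eigenvalues there are transcendental over $\C$.

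On the other hand, $A$ preserves the finite-dimensional $\C$-vector space $V$ by Claim \ref{cl26}. Hence $P(A)D=0$ for some non-zero polynomial $P$ with complex coefficients. As $P$ vanishes at no non-zero eigenvalue of $A$, we get $AD=0$. Adding the two cases gives $N_aD=0$.
\end{proof}

Let $\mathfrak h\subset\mathfrak{sp}(T)$ be the Lie subalgebra over $\oK$ that annihilates $D$. Identify $\mathfrak{sp}(T)$ with ${\rm Sym}^2T$, so that $N_a$ is a non-zero multiple of $\partial_a^2$. By (\ref{eqfill}) and Claim \ref{cl28}, we have $\partial_a^2\in\mathfrak h$ for all $a\in\sC$. For the same reason, the graph on $\sC$ in which $a$ and $b$ are joined when $\omega(\partial_a,\partial_b)\ne0$ is connected.

Up to a non-zero constant, the bracket on ${\rm Sym}^2T$ satisfies
$$[\xi\xi',\eta^2]=\omega(\xi,\eta)\,\xi'\eta+\omega(\xi',\eta)\,\xi\eta .$$
Suppose that ${\rm Sym}^2W\subset\mathfrak h$ for a subspace $W\subset T$, that $\eta^2\in\mathfrak h$, and that $\omega(\xi,\eta)\ne0$ for some $\xi\in W$. Taking $\xi'=\xi$ gives $\xi\eta\in\mathfrak h$. Taking $\xi'\in W$ arbitrary then gives ${\rm Sym}^2(W+\oK\eta)\subset\mathfrak h$.

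We start with $W=\oK\partial_a$ and repeat this step along the edges of the graph. By Claim \ref{cl27}, we arrive at $\mathfrak h=\mathfrak{sp}(T)$. As $\Symp(T)$ is connected, Proposition \ref{prop25} follows.
\end{proof}

We can now prove Theorem \ref{thm1}. Let $\varphi$ be pseudo-Anosov.

For (1), replacing $W$ by its top exterior power, we may assume that $\dim_KW=1$. The sections of the $r$-th tensor power of the tangent bundle of $X^0$ that lie in $W$ form a saturated subsheaf $\sL$ of rank one. It is $\varphi$-invariant, and it is invertible since $X^0$ is smooth. By Lemma \ref{lem21}, some power $\sL^{\otimes l}$ with $l\ge1$ has a generator $D$, which is unique up to a constant. So $D$ is a regular tensor of order $rl$ with $\varphi D\in\C^\times D$. By Proposition \ref{prop25}, $\Symp(T)$ fixes $D$. As $D$ spans $W^{\otimes l}$, the group $\Symp(T)$ preserves $W\otimes_K\oK$.

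For (2), suppose that $\varphi$ preserves a web. Let $W_1,\dots,W_l$ be all its members of one of the dimensions $e$ that occur. The product of the lines $\bigwedge^eW_j$ is a $\varphi$-invariant line in ${\rm Sym}^l(\bigwedge^eT)\subset T^{\otimes el}$, defined over $K$. By (1), it is stable under $\Symp(T)$. By unique factorization in the symmetric algebra, $\Symp(T)$ permutes the $W_j$. Being connected, it preserves each of them. This contradicts the irreducibility of $T$.

The tangent spaces to the fibers of a fibration as in Definition \ref{def1} would form an invariant web. So $\varphi$ is primitive.

Conversely, suppose that $\varphi$ is not pseudo-Anosov. By the Nielsen--Thurston classification \cite{FLP79}, some curve has a finite $\varphi$-orbit. The sum of the traces over this orbit is a non-constant invariant function $f\in R$. The algebraic closure of $\C(f)$ in $K$ is $\varphi$-stable, and defines an equivariant fibration of $X$ over a curve. So $\varphi$ is imprimitive, and Theorem \ref{thm1} is proved.

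Finally, let $(Y,f)$ be as in Corollary \ref{cor1}. The Galois conjugates over $K$ of a non-trivial $f$-invariant foliation on $Y$ would form a $\varphi$-invariant web. So there is no such foliation, and $f$ is primitive. A group automorphism of a torus or an abelian variety of dimension $n\ge2$ does preserve such a foliation, given by an eigenline in the Lie algebra. This proves Corollary \ref{cor1}.

\section{Proof of Theorem \ref{thm2}.}

Theorem \ref{thm2} is a consequence of the following regularity statement.

\begin{theorem}\label{thm31}
Let $\varphi$ and $\psi$ be pseudo-Anosov, and let $h\in\Bir(X)$ satisfy $h\circ\varphi=\psi\circ h$. Then $h\in\Aut(X)$.
\end{theorem}

\begin{proof}
Consider the prime divisors of $X$ along which some element of $h^*R\subset K$ has a pole. There are finitely many, because $R$ is finitely generated. They are permuted by $\varphi$, because
$$\varphi^*h^*R=h^*\psi^*R=h^*R .$$
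By Lemma \ref{lem22}, there are none. As $X$ is normal, $h^*R\subset R$. Exchanging $\varphi$ and $\psi$ gives the same inclusion for $h^{-1}$.
\end{proof}

By March\'e and Simon \cite{MS21}, there is an exact sequence
$$1\longrightarrow H^1(\Sigma,\Z/2\Z)\longrightarrow\Aut(X)\longrightarrow M\longrightarrow1,$$
split by the natural action of $M$ on $X$. So two elements of $M$ are conjugate in $\Aut(X)$ if and only if they are conjugate in $M$. With Theorem \ref{thm31}, this gives the first assertion of Theorem \ref{thm2}.

By Theorem \ref{thm31} with $\psi=\varphi$, the centralizer of $\varphi$ in $\Bir(X)$ lies in $\Aut(X)$. It therefore maps with finite kernel to the centralizer of $\varphi$ in $M$. The latter is contained in the image of the centralizer of $\varphi^2$ in $\Out(\pi)$, which is virtually cyclic by \cite{Mc82}. This proves Theorem \ref{thm2}.

\begin{thebibliography}{KPS03}

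\bibitem[Ba26]{Ba26} I. Banerjee, {\it Monodromy action on character varieties for Lefschetz pencils}, arXiv:2608.01700.

\bibitem[BS23]{BS23} G. Bellamy, T. Schedler, {\it Symplectic resolutions of character varieties}, Geom. Topol. {\bf 27} (2023).

\bibitem[Ca09]{Ca09} S. Cantat, {\it Bers and H\'enon, Painlev\'e and Schr\"odinger}, Duke Math. J. {\bf 149} (2009).

\bibitem[CL09]{CL09} S. Cantat, F. Loray, {\it Dynamics on character varieties and Malgrange irreducibility of Painlev\'e VI equation}, Ann. Inst. Fourier {\bf 59} (2009).

\bibitem[CM12]{CM12} L. Charles, J. March\'e, {\it Multicurves and regular functions on the representation variety of a surface in ${\rm SU}(2)$}, Comment. Math. Helv. {\bf 87} (2012); arXiv:0901.3064.

\bibitem[De74]{De74} P. Deligne, {\it La conjecture de Weil. I}, Publ. Math. IH\'ES {\bf 43} (1974).

\bibitem[FLP79]{FLP79} A. Fathi, F. Laudenbach, V. Po\'enaru, {\it Travaux de Thurston sur les surfaces}, Ast\'erisque {\bf 66--67} (1979).

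\bibitem[Go84]{Go84} W. Goldman, {\it The symplectic nature of fundamental groups of surfaces}, Adv. Math. {\bf 54} (1984).

\bibitem[Go86]{Go86} W. Goldman, {\it Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. {\bf 85} (1986).

\bibitem[Go97]{Go97} W. Goldman, {\it Ergodic theory on moduli spaces}, Ann. of Math. {\bf 146} (1997).

\bibitem[Go06]{Go06} W. Goldman, {\it Mapping class group dynamics on surface group representations}, Proc. Sympos. Pure Math. {\bf 74} (2006); arXiv:math/0509114.

\bibitem[GX11]{GX11} W. Goldman, E. Xia, {\it Ergodicity of mapping class group actions on ${\rm SU}(2)$-character varieties}, in: Geometry, Rigidity, and Group Actions, Univ. Chicago Press, 2011.

\bibitem[KPS03]{KPS03} L. Katzarkov, T. Pantev, C. Simpson, {\it Density of monodromy actions on non-abelian cohomology}, Adv. Math. {\bf 179} (2003).

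\bibitem[MS21]{MS21} J. March\'e, C.-L. Simon, {\it Automorphisms of character varieties}, Ann. H. Lebesgue {\bf 4} (2021); arXiv:1909.12539.

\bibitem[MS24]{MS24} J. March\'e, C.-L. Simon, {\it Valuations on the character variety: Newton polytopes and residual Poisson bracket}, Geom. Topol. {\bf 28} (2024); arXiv:2104.04340.

\bibitem[Mc82]{Mc82} J. McCarthy, {\it Normalizers and centralizers of pseudo-Anosov mapping classes}, preprint, 1982.

\bibitem[PH92]{PH92} R. Penner, J. Harer, {\it Combinatorics of train tracks}, Ann. of Math. Stud. {\bf 125}, Princeton Univ. Press, 1992.

\bibitem[PS00]{PS00} J. Przytycki, A. Sikora, {\it On skein algebras and ${\rm Sl}_2(\C)$-character varieties}, Topology {\bf 39} (2000).

\bibitem[Sa24]{Sa24} F. Saadi, {\it Non-ergodicity on the ${\rm SU}(2)$-character varieties}, arXiv:2404.00372.

\bibitem[Sa25]{Sa25} F. Saadi, {\it Pseudo-Anosov action on the ${\rm SU}(2)$-character variety of $S_2$}, arXiv:2505.08105.

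\bibitem[Zh09]{Zh09} D.-Q. Zhang, {\it Dynamics of automorphisms on projective complex manifolds}, J. Differential Geom. {\bf 82} (2009).

\end{thebibliography}

\end{document}
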